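\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{T1}{Theorem 1}
\newtheorem*{T2}{Theorem 2}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\E{\mathcal{E}}
\def\N{\mathcal{N}}
\def\UT{\mathrm{UT}}
\def\ctop{c^{\mathrm{top}}}
\def\d{\partial}
\def\co{\colon\thinspace}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Two uncomputable invariants of classical links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Mesmay, Rieck, Sedgwick, and Tancer showed that the 4-dimensional clasp number of a link is NP-hard to compute, leaving open whether it can be computed at all. Davis, Orson, and Park introduced the homotopy trivializing number, which counts the crossing changes needed to make a link homotopically trivial. We prove that no algorithm computes the homotopy trivializing number. We then use infection to prove that no algorithm computes the topological clasp number. In both cases the problem remains undecidable when the number of components and the bound to be tested are fixed. The proofs reduce from Hilbert's tenth problem, with one finger move playing the role of each unknown.
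\end{abstract}

\maketitle

\section{Introduction}

Many invariants of a link record the least number of moves needed to simplify it. The unlinking number counts crossing changes, and the 4-dimensional clasp number counts the double points of immersed disks which the link bounds in $B^4$. Each is a minimum over infinitely many choices, so it is not evident that an algorithm can find it. We show that for two invariants of this kind there is no such algorithm.

The known general results are lower bounds on complexity. Koenig and Tsvietkova \cite{KT} and de Mesmay, Rieck, Sedgwick, and Tancer \cite{MRST} showed that computing the unlinking number is NP-hard. The latter authors obtained the same conclusion for the smooth and topological clasp numbers. Undecidability is familiar for 4-manifolds, from Markov's theorem to recent work of Kegel, Li, and Ren \cite{KLR} and Gordon \cite{Gordon}. Those results come from groups with unsolvable word problem, which do not occur as link groups. For the standard 4-dimensional invariants of classical links, decidability has remained open. Manolescu's survey \cite{Manolescu} discusses the case of sliceness.

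Link homotopy is a setting where one might expect every such question to be decidable. Milnor's link groups \cite{Milnor} are nilpotent, and Habegger and Lin \cite{HL} gave an algorithm which decides whether two links are link-homotopic. Davis, Orson, and Park \cite{DOP} introduced the number of crossing changes needed to reach the trivial class and determined it for links of at most three components. Bosman, Davis, Martin, Otto, and Vance \cite{BDMOV} treated four components. Our first theorem shows that these calculations cannot be continued for all numbers of components.

We draw on several existing ideas. Encoding Diophantine equations by commutators in nilpotent groups goes back to Roman'kov \cite{Romankov}. Finger moves were introduced by Casson \cite{Casson}, and Milnor groups of immersed disks appear in the work of Freedman and Teichner \cite{FT} and Krushkal \cite{Krushkal}. Cochran, Friedl, and Teichner \cite{CFT} showed that infection along null-homotopic curves preserves topological sliceness. Cochran and Teichner \cite{CT} played infection by knots of large signature against the Cheeger--Gromov bound. Ionin, Ivanov, Kuzminskiy, and Mikhailov \cite{IIKM} recently used infection to constrain a list of words throughout a concordance class. Our contribution is a finger move which stores an arbitrary integer, together with a count which forces every minimal system of disks to store such integers.

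\subsection{Basic definitions and remarks}

Links in $S^3$ are ordered and oriented, and they are given to an algorithm by diagrams.

\begin{definition}
A \emph{disk system} for a link $L=L_1\cup\dots\cup L_m$ consists of properly immersed disks $\Delta_1,\dots,\Delta_m$ in $B^4$ with $\d\Delta_i=L_i$. Their union is required to be locally flat and embedded apart from finitely many transverse double points in the interior. A double point, or a crossing change, is \emph{mixed} if it involves two different components.
\qed
\end{definition}

\begin{definition}
The \emph{topological clasp number} $\ctop(L)$ is the least number of double points in a disk system for $L$. The \emph{homotopy trivializing number} $n_h(L)$ is the least number of mixed crossing changes in a sequence of isotopies and crossing changes taking $L$ to the unlink.
\qed
\end{definition}

The crossing changes in a sequence can be made simultaneously in one diagram. So we may perform the mixed ones first, which recovers the definition of $n_h$ in \cite{DOP}. Capping off the trace of such a sequence gives a smooth disk system with one mixed double point for each mixed crossing change.

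\subsection{Main results}

Our first result concerns crossing changes in dimension three. It is proven as Theorem \ref{HomotopyThm}.

\begin{T1}
There are integers $m$ and $N$ such that no algorithm decides whether a given $m$-component link $L$ satisfies $n_h(L)\le N$. The same holds for the least number of mixed double points in a smooth or topological disk system for $L$.
\end{T1}

The clasp number also counts self-intersections, and the number of these in the proof of Theorem 1 depends on the size of a solution to a Diophantine equation. Infection and Freedman's theorem let us replace it by a constant. The resulting statement is proven as Theorem \ref{ClaspThm}.

\begin{T2}
There are integers $m'$ and $N'$ such that no algorithm decides whether a given $m'$-component link $L$ satisfies $\ctop(L)\le N'$.
\end{T2}

It follows that neither invariant can be computed up to a bounded error (Corollary \ref{Approx}). Our methods do not settle the corresponding questions for the smooth clasp number, for the unlinking number, or for knots.

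\subsection{Organization of the paper}

In Section \ref{Groups}, we recall Milnor groups and compute them for the disk systems that we need.

In Section \ref{Infection}, we review infection and prove two propositions about its effect on disk systems.

In Section \ref{Encoding}, we turn a system of equations into a list of words, and we show how to read a solution off a disk system.

In Section \ref{Homotopy}, we prove Theorem 1.

In Section \ref{Clasp}, we prove Theorem 2 and list some questions which remain.

\medskip
\textbf{Notation:}
\begin{itemize}
\item $[g,h]=ghg^{-1}h^{-1}$, and $\gamma_qG$ is the lower central series, with $\gamma_1G=G$.
\item $\ncl{S}$ is the normal closure of $S$.
\item $E_L$ is the exterior of a link $L$.
\item $\UT_n$ is the group of upper unitriangular $n\times n$ integer matrices.
\end{itemize}

\section{Milnor groups}\label{Groups}

\subsection{Definitions}

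Let $G$ be a group normally generated by elements $\mu_1,\dots,\mu_m$. We call the conjugates of $\mu_i$ the $i^{\mathrm{th}}$ \emph{meridians}.

\begin{definition}
The \emph{Milnor group} $RG$ is the largest quotient of $G$ in which, for each $i$, any two $i^{\mathrm{th}}$ meridians commute. We write $N_i$ for the normal closure of $\mu_i$ in $RG$.
\qed
\end{definition}

The group $RG$ is a product of the $m$ abelian normal subgroups $N_i$. By Fitting's theorem it is nilpotent of class at most $m$. Hence it is generated by any $m$ meridians, one of each kind. In particular, if $F$ is free on $x_1,\dots,x_m$, then $RF$ is finitely presented and Hopfian. Since $N_i$ is abelian and normal, for every $h\in RG$,
\begin{equation}\label{Linear}
g\mapsto[g,h]\quad\text{and}\quad g\mapsto[h,g]\quad\text{are homomorphisms } N_i\to N_i.
\end{equation}

We say that a link $L$ has \emph{trivial longitudes} if for each $i$ the $i^{\mathrm{th}}$ longitude lies in $N_i\subset R\pi_1E_L$. Equivalently, $L_i$ is trivial in the Milnor group of the remaining components. This property passes to sublinks and implies that all linking numbers vanish. We need two theorems of Milnor \cite{Milnor}.
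\begin{itemize}
\item A link which is link-homotopic to the unlink has trivial longitudes.
\item If a knot $C\subset E_L$ is trivial in $R\pi_1E_L$, then $L\cup C$ is link-homotopic to the split union of $L$ and an unknot.
\end{itemize}

\subsection{Unitriangular representations}

For $p<q$, say that an integer matrix has \emph{type} $(p,q)$ if it equals $\alpha\beta^T$, where the column vectors $\alpha$ and $\beta$ satisfy $\alpha_p=\beta_q=1$, $\alpha_i=0$ for $i>p$, and $\beta_i=0$ for $i<q$. Every conjugate in $\UT_n$ of the elementary matrix $I+E_{p,p+1}$ has the form $I+X$ with $X$ of type $(p,p+1)$.

\begin{lemma}\label{Matrices}
Let $X=\alpha\beta^T$ have type $(p,q)$ and let $Y=\alpha'\beta'^T$ have type $(p',q')$, with $q\le p'$. Then for all $e,f\in\Z$,
\[
[I+eX,\,I+fY]=I+ef\,\xi\,\alpha\beta'^T,\qquad\text{where }\xi=\beta^T\alpha'.
\]
The matrix $\alpha\beta'^T$ has type $(p,q')$, and $\xi=1$ if $q=p'$.
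\end{lemma}

\begin{proof}
Comparing supports gives $X^2=Y^2=YX=0$. Multiplying out the commutator then leaves $I+efXY$. If $q=p'$, the supports of $\beta$ and $\alpha'$ meet only at the index $q$.
\end{proof}

Two matrices of the same type have zero product. So any ordering of the generators of $F$ gives a homomorphism $RF\to\UT_{m+1}$ which sends the $p^{\mathrm{th}}$ generator to $I+E_{p,p+1}$. We call it the \emph{representation of the ordering}. Generators which are not adjacent in the ordering have commuting images.

\subsection{The Milnor group of a disk system}

A disk system has a regular neighborhood which is a plumbing of disk bundles \cite[Section 9.3]{FQ}. Let $V$ be the exterior of this neighborhood, and put $G=\pi_1V$. The group $G$ is normally generated by meridians, and deleting a disk from the system has the effect of killing its meridians. Near each double point $p$ there is a Clifford torus in $V$. It carries a commuting pair $\alpha_p,\beta_p$ of meridians of the two sheets at $p$. By Alexander duality, $H_1(V)$ is free abelian on the meridians and $H_2(V)$ is free abelian on the Clifford tori.

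The next lemma is a standard consequence of Stallings' exact sequence \cite{Stallings}; compare \cite{FT,Krushkal}. Choose meridians $\mu_1,\dots,\mu_m\in G$. They define a surjection $F\to G/\gamma_{m+1}G$. For each $p$, choose conjugates $\tilde\alpha_p,\tilde\beta_p\in F$ of the appropriate generators which map to $\alpha_p,\beta_p$ in this quotient.

\begin{lemma}\label{Presentation}
The kernel of $RF\to RG$ is normally generated by the commutators $[\tilde\alpha_p,\tilde\beta_p]$ at the mixed double points $p$.
\end{lemma}

\begin{proof}
Let $P$ be the quotient of $F$ by the commutators at all the double points, so that $P$ maps onto $G/\gamma_{m+1}G$. We show by induction that $P/\gamma_qP\to G/\gamma_qG$ is an isomorphism for $2\le q\le m+1$. This is clear for $q=2$. Assume it for some $q\le m$. For $H=P$ and $H=G$ we have exact sequences
\[
H_2(H)\longrightarrow H_2(H/\gamma_qH)\longrightarrow\gamma_qH/\gamma_{q+1}H\longrightarrow0.
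\]
Their last two terms are compatible, as one sees by mapping both groups to $G/\gamma_{m+1}G$. The group $H_2(G)$ is generated by the Clifford tori. The image of each torus in $H_2(G/\gamma_qG)$ comes from $H_2(P)$, because $\tilde\alpha_p$ and $\tilde\beta_p$ commute in $P$. So the surjection $\gamma_qP/\gamma_{q+1}P\to\gamma_qG/\gamma_{q+1}G$ is injective, which completes the induction.

Milnor groups have class at most $m$, so $RP\cong RG$. The commutators at self-intersections are already trivial in $RF$.
\end{proof}

Two double points could impose two independent relations. We now show that they impose only one when the longitudes are trivial. Call a disk system \emph{matched} if each disk either has no mixed double points or has exactly two, both with the same other disk.

\begin{lemma}\label{Matched}
Let $\Delta$ be a matched disk system for a link with trivial longitudes. Then for a suitable choice of meridians,
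\[
RG\cong RF\big/\ncl{\,[x_i,x_j] : i\ne j,\ \Delta_i\cap\Delta_j\ne\emptyset\,}.
\]
\end{lemma}

\begin{proof}
Suppose that $\Delta_i\cap\Delta_j=\{p,p'\}$. The two points have opposite signs, since the linking number is zero. Choose $\mu_i=\alpha_p$ and $\mu_j=\beta_p$. We can do this for all intersecting pairs at once because the system is matched. Take $\tilde\alpha_p=x_i$ and $\tilde\beta_p=x_j$.

Join $p$ to $p'$ by an embedded arc in $\Delta_i$ which misses the other double points, and base the torus at $p'$ using a push-off of this arc. Then $\alpha_{p'}=\mu_i$, and we take $\tilde\alpha_{p'}=x_i$. In the exterior of the disks other than $\Delta_i$, the twice-punctured disk $\Delta_i$ shows that $L_i$ is conjugate to $(\beta_p\beta_{p'}^{-1})^{\pm1}$. The Milnor group of that exterior is $RG/N_i$, and $L_i$ is trivial there by hypothesis. Hence $\beta_{p'}=\mu_j$ in $RG/N_i$.

Let $\N$ be the kernel of $RF\to RG$. We have shown that $\tilde\beta_{p'}=x_jyz$ in $RF$, with $y\in N_i$ and $z\in\N$. The element $y$ commutes with $x_i$, and $z$ is central modulo $[\N,RF]$. So
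\[
[x_i,\tilde\beta_{p'}]\equiv[x_i,x_j]\pmod{[\N,RF]}.
\]
Let $\N_0$ be the normal closure of the commutators in the statement. By Lemma \ref{Presentation}, $\N=\N_0\,[\N,RF]$. Since $RF$ is nilpotent, $\N=\N_0$.
\end{proof}

\section{A review of infection}\label{Infection}

This section is used only for Theorem 2. Its two propositions adapt arguments of \cite{CFT} and \cite{CT} to disks with double points.

\subsection{Infection by a knot}

Informally, one infects a link by tying a knot $J$ into all the strands which pass through an unknotted curve.

\begin{definition}
Let $\eta=\eta_1\cup\dots\cup\eta_r\subset E_L$ be an unlink in $S^3$. Replace a tubular neighborhood of each $\eta_i$ by a copy of $E_J$, gluing the zero-framed longitude of $\eta_i$ to the meridian of $J$ and the meridian of $\eta_i$ to the longitude of $J$. The resulting manifold is $S^3$, and the image of $L$ in it is the \emph{infected link} $L(\eta,J)$. We write $\eta_i$ also for the longitude of $\eta_i$, which lies in the exterior of $L(\eta,J)$.
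\qed
\end{definition}

Collapsing each copy of $E_J$ to a solid torus gives a \emph{pinch map} $E_{L(\eta,J)}\to E_L$. It preserves meridians, longitudes, and the curves $\eta_i$.

Suppose that $J$ has Arf invariant zero. Then the zero-surgery $M_J$ bounds a compact spin 4-manifold $W_J$ such that $\pi_1W_J\cong\Z$ is generated by the meridian and the intersection form on $H_2(W_J)$ is hyperbolic. To obtain $W_J$, take a $(0)$-solution in the sense of \cite{COT1} and kill the commutator subgroup by surgery. If $\eta$ lies in the boundary of a 4-manifold, we can \emph{attach $W_J$ along $\eta_i$} by identifying the surgery solid torus in $M_J$ with a neighborhood of $\eta_i$. This preserves the fundamental group and infects the boundary.

\subsection{Infection along null-homotopic curves}

We use the sphere embedding theorem \cite{FQ,PRT} in the following form. Let $X$ be a connected 4-manifold whose fundamental group is finitely generated and nilpotent. Let $A_i,B_i$ be framed immersed spheres in $X$ whose equivariant intersection and self-intersection numbers satisfy $\lambda(A_i,A_j)=0$, $\mu(A_i)=0$, and $\lambda(A_i,B_j)=\delta_{ij}$. Then the $A_i$ are homotopic to disjoint, locally flat, framed embedded spheres which have geometrically dual spheres.

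\begin{proposition}\label{Remove}
Let $L$ have a disk system with $d$ double points and exterior $V$. Suppose that $\pi_1V$ is nilpotent, that each $\eta_i$ is null-homotopic in $V$, and that $J$ has Arf invariant zero. Then $\ctop(L(\eta,J))\le d$.
\end{proposition}

\begin{proof}
Attach a copy of $W_J$ to $B^4$ along each $\eta_i$. Call the result $B'$, and let $V'\subset B'$ be the union of $V$ with these copies. Then $B'$ is simply connected, $H_2(B')$ is the sum of the groups $H_2(W_J)$, and $\pi_1V'=\pi_1V$. The original disks lie in $B'$ and are bounded by $L(\eta,J)\subset\d B'=S^3$.

Since $\pi_1W_J\cong\Z$ and $W_J$ is spin, a hyperbolic basis of $H_2(W_J)$ is represented by framed immersed spheres. Each $\pi_1W_J$ maps trivially to $\pi_1V'$. So the equivariant intersection and self-intersection numbers of these spheres in $V'$ are the integer ones. Apply the sphere embedding theorem in $V'$, and perform surgery on the embedded spheres. This turns $B'$ into a simply connected manifold with $H_2=0$ and boundary $S^3$, which is homeomorphic to $B^4$ by Freedman's theorem \cite{FQ}. The surgeries take place away from the disks.
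\end{proof}

\subsection{Infection by a knot of large signature}

For a closed oriented 3-manifold $Y$ and a homomorphism $\phi\co\pi_1Y\to\Gamma$, let $\rho(Y,\phi)$ be the von Neumann $\rho$-invariant. We take $\Gamma$ to be finitely generated, torsion-free, and nilpotent. We need the following facts.
\begin{itemize}
\item[(1)] If $Y$ bounds a compact topological 4-manifold $X$ over $\Gamma$, then $\rho(Y,\phi)=\sigma^{(2)}_\Gamma(X)-\sigma(X)$ \cite[Section 5]{COT1}.
\item[(2)] For such $X$, we have $|\sigma^{(2)}_\Gamma(X)|\le b_2^{(2)}(X;\Gamma)\le b_2(X)$. The second inequality follows from Strebel's theorem \cite{Strebel}; see \cite{CH}.
\item[(3)] There is a constant $C_Y$ with $|\rho(Y,\phi)|\le C_Y$ for all $\Gamma$ and $\phi$ \cite{CG}.
\item[(4)] If $\phi\co\pi_1M_J\to\Gamma$ has infinite cyclic image, then $\rho(M_J,\phi)$ is the average $\rho_0(J)$ of the Levine--Tristram signatures of $J$ \cite{COT2}. This average is additive under connected sum, and it is $\pm4/3$ for a trefoil.
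\end{itemize}

\begin{proposition}\label{Force}
For every link $L$ and integer $d$ there is a knot $J$ of Arf invariant zero with the following property. Let $\eta\subset E_L$ be any unlink in $S^3$, and let $V$ be the exterior of a disk system for $L(\eta,J)$ with at most $d$ double points. Then every homomorphism $\phi\co\pi_1V\to\UT_n$, for any $n$, kills every $\eta_i$.
\end{proposition}

\begin{proof}
The boundary of $V$ is the union of $E_{L(\eta,J)}$ and a graph manifold built from circle bundles over the punctured disks. The graph manifold is determined by the signs of the double points and the disks on which they lie. So is the gluing, since the framing of a disk differs from the zero framing by twice its signed number of self-intersections. Thus $\d V$ is the infection along $\eta$ of a closed manifold $Y\supset E_L$, and $Y$ belongs to a finite list which depends only on $L$ and $d$. Let $C$ be the largest constant $C_Y$ for this list. Take $J$ to be a sum of an even number of right-handed trefoils, with $|\rho_0(J)|>C+d$.

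The intersection form of $V\subset B^4$ is zero, and $b_2(V)\le d$. So $|\rho(\d V,\phi)|\le d$ by (1) and (2).

We compute the same invariant in a second way, as in \cite[Lemma 2.3]{CHL}. Let $X$ be the cobordism from $Y$ to $\d V$ obtained by attaching copies of $W_J$ to $Y\times[0,1]$ along the $\eta_i$. A knot group has cyclic image in any nilpotent group, so $\phi|\d V$ extends over $X$. The inclusion of each gluing solid torus into $W_J$ is injective on $H_1$, with either ordinary or $L^2$ coefficients. By the Mayer--Vietoris sequence, the ordinary and $L^2$ signatures of $X$ are therefore the sums of those of the copies of $W_J$. By (1) and (4),
\[
\rho(\d V,\phi)=\rho(Y,\phi)\pm e\,\rho_0(J),
\]
where $e$ is the number of indices $i$ with $\phi(\eta_i)\ne1$. Hence $e\,|\rho_0(J)|\le C+d$, and $e=0$.
\end{proof}

\section{Encoding equations}\label{Encoding}

\subsection{The test words}

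By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Matiyasevich}, there is an integer polynomial $Q(n,y_1,\dots,y_r)$ such that the set of $n\ge0$ for which $Q=0$ has an integer solution is not recursive. Introduce a new unknown for each step in evaluating $Q$, and copy unknowns as needed. We obtain an integer $k\ge2$ and systems $\E_n$ of equations in unknowns $\xi_1,\dots,\xi_k$ with these properties:
\begin{itemize}
\item each equation has the form $P=0$, where $P$ is an integer polynomial of degree at most one in each unknown;
\item one equation is $\xi_1-n=0$, and the others do not depend on $n$;
\item no algorithm decides, given $n$, whether $\E_n$ has a solution in $\Z^k$.
\end{itemize}

Each unknown $\xi_l$ will use three link components, labeled $a_l$, $t_l$, and $b_l$. Informally, $\xi_l$ is the number of times that a finger from $a_l$ to $b_l$ winds around $t_l$. There is one further component, labeled $c$. From now on $F$ is the free group on these $3k+1$ letters. Put
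\[
u_l=[a_l,b_l],\qquad v_l=[a_l,[t_l,b_l]],\qquad r_l(\xi)=[a_l,\,t_l^{-\xi}b_lt_l^{\xi}].
\]

\begin{definition}
Write a polynomial of degree at most one in each unknown as $P=\sum_{S}P_S\prod_{l\in S}\xi_l$, where $S$ runs over the subsets of $\{1,\dots,k\}$. Let $z_l^S=u_l$ if $l\in S$, and let $z_l^S=v_l$ otherwise. Set
\[
\tau_P=\prod_S\big[z_1^S,[z_2^S,\dots,[z_{k-1}^S,z_k^S]\dots]\big]^{P_S},
\]
with the factors in any fixed order. The \emph{tests} for $\E_n$ are the words $\tau_P$ for the equations $P=0$ of $\E_n$, together with the words $f_l=[u_l,t_l]$ for $l=1,\dots,k$.
\qed
\end{definition}

The tests do not involve $c$, and their number does not depend on $n$. Let $w=[v_1,[v_2,\dots,[v_{k-1},v_k]\dots]]$.

\begin{lemma}\label{Words}
Let $\xi\in\Z^k$.
\begin{itemize}
\item[(A)] In any quotient of $RF$ where $u_l=v_l^{\xi_l}$ for all $l$, we have $f_l=1$ and $\tau_P=w^{P(\xi)}$.
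\item[(B)] If $\xi$ solves $\E_n$, then all the tests for $\E_n$ are trivial in the group
\[
RF/\ncl{r_1(\xi_1),\dots,r_k(\xi_k)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (A), note that $v_l$ lies in the abelian group $N_{t_l}$, so its powers commute with $t_l$. Also $v_l\in N_{a_l}$, and each iterated commutator in $\tau_P$ lies in $N_{a_k}$. So (\ref{Linear}) lets us pull out the exponents $\xi_l$ one at a time.

For (B), apply (\ref{Linear}) first to $N_{t_l}$ and then to $N_{b_l}$. This gives $t_l^{-\xi}b_lt_l^{\xi}=[t_l,b_l]^{-\xi}b_l$ and then $r_l(\xi)=v_l^{-\xi}u_l$ in $RF$. Now use (A).
\end{proof}

\subsection{Reading a solution off a disk system}

The next proposition supplies the lower bounds in both theorems. Let $L$ be a link whose components are labeled by the generators of $F$. Fix one meridian for each component, giving a surjection $j\co RF\to R\pi_1E_L$. For a disk system with exterior group $G$, let $\iota\co RF\to RG$ be the composite of $j$ with the map induced by inclusion.

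\begin{proposition}\label{Key}
Suppose that $L$ has trivial longitudes and bounds a disk system with at most $2k$ mixed double points. Suppose that for each test $\tau$ for $\E_n$ there is a conjugate $c_\tau$ of $c$ such that every homomorphism from $RG$ to a group $\UT_N$ kills $\iota[\tau,c_\tau]$. Then $\E_n$ has an integer solution.
\end{proposition}

\begin{proof}
We first locate the mixed double points. Fix $l$, and let $S_l$ be the subsystem consisting of the four disks $a_l,b_l,t_l,c$. We drop the subscript $l$ on the letters for the moment. Any two disks meet in an even number of points. Suppose that $S_l$ has no mixed double points, or that it has exactly two and these lie on a pair other than $\{a,b\}$. Choose an ordering in which that pair is not adjacent:
\[
(b,a,t,c)\ \text{ for the pair }\{b,t\},\qquad (t,a,b,c)\ \text{ for the pair }\{t,c\},
\]
and $(a,b,t,c)$ in all other cases. By Lemma \ref{Matched}, the representation of this ordering is defined on the Milnor group of $S_l$, and hence on $RG$. It sends $\iota(a),\iota(b),\iota(t),\iota(c_{f_l})$ to conjugates of the corresponding elementary matrices. In each of the three orderings, Lemma \ref{Matrices} shows that
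\[
\iota[f_l,c_{f_l}]=\iota\big[[[a,b],t],c_{f_l}\big]\longmapsto I\pm E_{1,5}.
\]
This contradicts the hypothesis.

So each $S_l$ has at least two mixed double points. Different $S_l$ share only the disk $c$, so they share no mixed double points. As there are at most $2k$ in all, each $S_l$ has exactly two, these lie on the disks $a_l$ and $b_l$, and there are no others. In particular, the whole system is matched.

Now take the ordering $(a_1,t_1,b_1,\dots,a_k,t_k,b_k,c)$. No $a_l$ is adjacent to $b_l$, so by Lemma \ref{Matched} its representation is defined on $RG$. Let $\psi\co RF\to\UT_{3k+2}$ be the composite with $\iota$. It sends each generator to a conjugate of the corresponding elementary matrix. Write
\[
\psi(a_l)=I+\alpha_l\beta_l^T,\qquad\psi(b_l)=I+\alpha_l'\beta_l'^T,
\]
where the two rank one matrices have types $(3l-2,3l-1)$ and $(3l,3l+1)$. Define $\xi_l=\beta_l^T\alpha_l'\in\Z$. Lemma \ref{Matrices} gives
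\[
\psi(v_l)=I+\alpha_l\beta_l'^T,\qquad\psi(u_l)=I+\xi_l\,\alpha_l\beta_l'^T=\psi(v_l)^{\xi_l}.
\]
The same lemma shows that $\psi(w)=I+X$ with $X$ of type $(1,3k+1)$. By Lemma \ref{Words}(A), $\psi(\tau_P)=I+P(\xi)X$. One more application of Lemma \ref{Matrices} yields
\[
\psi[\tau_P,c_{\tau_P}]=I+P(\xi)\,E_{1,3k+2}.
\]
Hence $P(\xi)=0$ for every equation of $\E_n$.
\end{proof}

\section{The homotopy trivializing number}\label{Homotopy}

\subsection{The links}

We would like to make each test the longitude of a link component. A few crossing changes on such a component could defeat its test, so we repeat each test many times. We then join the copies along one common component, which lets a single homotopy remove all of them.

Recall that the Bing double of the core of a solid torus $H$ is a link $C\cup D\subset H$ with the following properties. Each component is an unknot contained in a ball in $H$. The component $D$ bounds a punctured torus in $H\setminus C$, obtained from a disk by tubing along an arc of $C$. One basis curve of this surface is a meridian of $C$, and the other is homotopic in $H$ to the core. The same holds with $C$ and $D$ exchanged.

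\begin{definition}
Let $U$ be the unlink with $3k$ components $a_l,t_l,b_l$. List the tests for $\E_n$ as $\tau_1,\dots,\tau_M$, with each test repeated $2k+1$ times. Choose disjoint solid tori $H_\nu\subset E_U$ whose cores represent the $\tau_\nu$, and let $C_\nu\cup D_\nu\subset H_\nu$ be the Bing doubles of the cores. Join the $C_\nu$ by $M-1$ bands into a single knot $c$. Choose the bands to miss $U$, the punctured tori bounded by the $D_\nu$, and the insides of their tubes. Put
\[
\Lambda_n=U\cup c\cup D_1\cup\dots\cup D_M.\qedhere
\]
\end{definition}

A diagram of $\Lambda_n$ can be computed from $n$. The number of components does not depend on $n$, and all linking numbers vanish.

\subsection{The reduction}

\begin{theorem}\label{HomotopyThm}
The following are equivalent:
\begin{itemize}
\item[(1)] $\E_n$ has an integer solution.
\item[(2)] $n_h(\Lambda_n)\le2k$.
\item[(3)] $\Lambda_n$ has a disk system with at most $2k$ mixed double points.
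\end{itemize}
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2): Let $\xi$ be a solution. The sublink $U'=U\cup D_1\cup\dots\cup D_M$ is an unlink. Its group $F'$ is free on the $a_l,t_l,b_l$ and on meridians $d_\nu$ of the $D_\nu$. In $F'$, the curve $C_\nu$ is conjugate to $[\lambda_\nu,d_\nu']^{\pm1}$, where $d_\nu'$ is a conjugate of $d_\nu$ and $\lambda_\nu\equiv\tau_\nu$ modulo $\ncl{d_\nu}$. The knot $c$ is a product of conjugates of the $C_\nu^{\pm1}$.

Consider the quotient of $RF'$ by the $r_l(\xi_l)$. There $\tau_\nu=1$ by Lemma \ref{Words}(B). So $\lambda_\nu$ lies in the normal closure of $d_\nu$ and commutes with $d_\nu'$. Thus $c$ is trivial in this quotient.

Shrink each $b_l$, pass it through $t_l$ a total of $|\xi_l|$ times in the appropriate direction, and return it to its place. This is an isotopy from $U'$ to itself. It induces the automorphism $b_l\mapsto t_l^{\xi_l}b_lt_l^{-\xi_l}$ of $F'$, which takes $r_l(\xi_l)$ to $[a_l,b_l]$. After this isotopy, $c$ is trivial in the quotient of $RF'$ by the $[a_l,b_l]$.

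Homotope $c$ into a neighborhood of the standard bouquet of meridians. Then make $k$ crossing changes away from this neighborhood, turning each $a_l\cup b_l$ into a Hopf link. This turns $U'$ into a split union $U''$ of Hopf links and unknots, with group $F'/\ncl{[a_1,b_1],\dots,[a_k,b_k]}$. The knot $c$ is trivial in the Milnor group of $U''$. By Milnor's theorem, a link homotopy makes $c$ a split unknot. Another $k$ crossing changes give the unlink.

(2) $\Rightarrow$ (3): Cap off the trace of the crossing changes.

(3) $\Rightarrow$ (1): We apply Proposition \ref{Key} to $L=U\cup c$ and the disks which it bounds. The knot $c$ is null-homotopic in $E_U$, so $L$ has trivial longitudes. Choose the meridians of $U$ in $\pi_1E_L$ to lift the generators of $\pi_1E_U$.

Since the linking numbers vanish, at most $k$ pairs of disks in the full system meet. So at most $2k$ disks have mixed double points. Hence each test $\tau$ equals some $\tau_\nu$ for which the disk bounded by $D_\nu$ meets no other disk. This $D_\nu$ is null-homotopic in the exterior of the disks bounded by $L$.

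The punctured torus shows that $D_\nu$ is conjugate in $R\pi_1E_L$ to $[\lambda,\mu]^{\pm1}$, where $\mu$ is a meridian of $c$ and $\lambda\in j(\tau)N_c$. Since $N_c$ is abelian, $[\lambda,\mu]=[j(\tau),\mu]$. Since $j$ is onto, $\mu=j(c_\tau)$ for a conjugate $c_\tau$ of $c$. Thus $\iota[\tau,c_\tau]=1$ for every test $\tau$, and Proposition \ref{Key} gives a solution.
\end{proof}

The disks obtained from (2) are smooth, so (3) may be read in either category. This proves Theorem 1.

\section{The topological clasp number}\label{Clasp}

\subsection{The base link}

We need disks whose exterior has group exactly $RF$. These disks must have self-intersections. To keep a competing disk system from trading those for mixed double points, we make the signatures of the components require every one of them.

\begin{lemma}\label{Base}
There is a link $L^0$, with components labeled by the generators $x_i$ of $F$, which bounds a smooth disk system $\Delta^0$ with the following properties.
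\begin{itemize}
\item[(A)] There are no mixed double points.
\item[(B)] The exterior $V^0$ has $\pi_1V^0=RF$, with the $x_i$ as meridians. Each word in $F$ is represented by a curve in $E_{L^0}$ which can be found effectively.
\item[(C)] If the $i^{\mathrm{th}}$ disk has $s_i$ self-intersections, then $|\sigma(L^0_i)|=2s_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $RF$ is finitely presented, finitely many of the relators $[x_i,gx_ig^{-1}]$ suffice to present it. Let $s_i$ be the number of these for the index $i$.

Start with the unlink $O$, whose group is $F$. In a ball around $O_i$, choose $s_i$ disjoint framed arcs with ends on $O_i$ such that clasping along them turns $O_i$ into a sum of $s_i$ right-handed trefoils. Assign one relator to each arc. Now move each arc by an isotopy which is allowed to cross the components other than $O_i$. Each such crossing multiplies the class of the arc by a conjugate of some $x_j^{\pm1}$ with $j\ne i$, and we may choose that conjugate freely. So we can give the arc its assigned class $g$, up to a power of $x_i$ on the right. Keep all the arcs disjoint, and clasp along them to obtain $L^0$. Its $i^{\mathrm{th}}$ component is still a sum of $s_i$ right-handed trefoils.

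Undo the clasps and cap off $O$ by standard disks to obtain $\Delta^0$. The exterior of the standard disks has group $F$. Each double point adds a 2-handle along the commutator of the meridians at the two ends of its arc \cite{Casson}. So $\pi_1V^0=RF$. A curve which misses $O$ and a neighborhood of the arcs lies in $E_{L^0}$ and represents the same word in $\pi_1V^0$ as in $\pi_1E_O$.
\end{proof}

Put $N'=2k+\sum_is_i$. Let $J$ be the knot given by Proposition \ref{Force} for the link $L^0$ and the integer $d=N'$. None of $L^0$, $N'$, and $J$ depends on $n$.

\begin{definition}
For each test $\tau$ for $\E_n$, choose a curve $\eta_\tau\subset E_{L^0}$ which represents $[\tau,c]$ in $\pi_1V^0$. Change crossings among these curves so that they form an unlink $\eta$ in $S^3$. Put $\Lambda_n'=L^0(\eta,J)$.
\qed
\end{definition}

The link $\Lambda_n'$ has $3k+1$ components, and a diagram of it can be computed from $n$. Indeed, a search through Reidemeister moves finds a diagram in which each $\eta_\tau$ is a small circle around a bundle of parallel strands, and we tie $J$ into each bundle.

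\subsection{The reduction}

\begin{theorem}\label{ClaspThm}
The system $\E_n$ has an integer solution if and only if $\ctop(\Lambda_n')\le N'$.
\end{theorem}

\begin{proof}
Suppose that $\xi$ is a solution. A finger move between two disks creates two double points. It changes the group of the exterior by one relation, which makes the meridians at the two ends of the guiding arc commute \cite{Casson}. For each $l$, make a finger move between the disks $a_l$ and $b_l$ of $\Delta^0$ which adds the relation $r_l(\xi_l)$. We get a disk system for $L^0$ with $N'$ double points, whose exterior has the nilpotent group
\[
RF/\ncl{r_1(\xi_1),\dots,r_k(\xi_k)}.
\]
Every $\eta_\tau$ is trivial in this group by Lemma \ref{Words}(B). So $\ctop(\Lambda_n')\le N'$ by Proposition \ref{Remove}.

Conversely, suppose that $L=\Lambda_n'$ has a disk system with at most $N'$ double points. We check the hypotheses of Proposition \ref{Key}.

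First we count the mixed double points. Each $\eta_\tau$ has linking number zero with each component of $L^0$. So the infection preserves the Seifert form of each component, and $|\sigma(L_i)|=2s_i$. Resolving the self-intersections of the $i^{\mathrm{th}}$ disk gives a locally flat surface whose genus is their number. The bound $|\sigma|\le2g$ holds for locally flat surfaces \cite{Powell}, so this disk has at least $s_i$ self-intersections. At most $2k$ double points are left to be mixed.

Next we choose the meridians. The pinch map and the inclusion $E_{L^0}\subset V^0$ induce a homomorphism $\theta\co R\pi_1E_L\to RF$. It sends meridians to conjugates of the generators. Any choice of meridians gives a surjection $RF\to R\pi_1E_L$, and its composite with $\theta$ is onto because $RF$ is nilpotent. As $RF$ is Hopfian, $\theta$ is an isomorphism. Each $\theta^{-1}(x_i)$ is then represented by a meridian, and we take $j=\theta^{-1}$. By Lemma \ref{Base}(A), $\theta$ sends the $i^{\mathrm{th}}$ longitude into $N_i$. So $L$ has trivial longitudes.

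Finally, $j[\tau,c]$ is conjugate to $\eta_\tau$ in $R\pi_1E_L$. By Proposition \ref{Force}, every homomorphism from the group of the disk system to a unitriangular group kills $\eta_\tau$. Thus Proposition \ref{Key} applies with $c_\tau=c$, and $\E_n$ has a solution.
\end{proof}

This proves Theorem 2, with $m'=3k+1$.

\subsection{Final remarks and future directions}

Once the number of components is allowed to grow, even an approximation is out of reach.

\begin{corollary}\label{Approx}
For no constant $e$ is there an algorithm which computes $n_h$, or $\ctop$, with error at most $e$ on all links.
\end{corollary}

\begin{proof}
Take the split union of $R>2e$ copies of $\Lambda_n'$. If $\E_n$ is solvable, its clasp number is at most $RN'$. If not, the disks bounded by each copy have more than $N'$ double points among themselves, so the clasp number is at least $RN'+R$. An approximation with error at most $e$ would separate these cases. The same argument applies to $\Lambda_n$ and mixed double points, by Theorem \ref{HomotopyThm}.
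\end{proof}

The lower bound in Theorem \ref{ClaspThm} holds for smooth disks as well. The topological category enters through Proposition \ref{Remove}, where Freedman's theorem removes a number of intersections that depends on the solution. The restriction to links enters through Proposition \ref{Key}, which needs to tell mixed double points from self-intersections. So the following questions require further ideas:
\begin{itemize}
\item[(1)] Are the smooth clasp number and the unlinking number of a link computable?
\item[(2)] Is the topological clasp number of a knot computable?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{BDMOV} A.~Bosman, C.~W.~Davis, T.~Martin, C.~Otto, and K.~Vance, \emph{How many crossing changes or Delta-moves does it take to get to a homotopy trivial link?}, preprint (2025).

\bibitem{Casson} A.~J.~Casson, \emph{Three lectures on new infinite constructions in 4-dimensional manifolds}, in: \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986.

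\bibitem{CG} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985).

\bibitem{CFT} T.~D.~Cochran, S.~Friedl, and P.~Teichner, \emph{New constructions of slice links}, Comment. Math. Helv. 84 (2009).

\bibitem{CH} T.~D.~Cochran and S.~Harvey, \emph{Homology and derived series of groups}, Geom. Topol. 9 (2005).

\bibitem{CHL} T.~D.~Cochran, S.~Harvey, and C.~Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. 13 (2009).

\bibitem{COT1} T.~D.~Cochran, K.~E.~Orr, and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).

\bibitem{COT2} T.~D.~Cochran, K.~E.~Orr, and P.~Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. 79 (2004).

\bibitem{CT} T.~D.~Cochran and P.~Teichner, \emph{Knot concordance and von Neumann $\rho$-invariants}, Duke Math. J. 137 (2007).

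\bibitem{DOP} C.~W.~Davis, P.~Orson, and J.~Park, \emph{The relative Whitney trick and its applications}, Selecta Math. 28 (2022).

\bibitem{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{FT} M.~H.~Freedman and P.~Teichner, \emph{4-manifold topology I: Subexponential groups}, Invent. Math. 122 (1995).

\bibitem{Gordon} C.~McA.~Gordon, \emph{The recognition problem for 4-manifolds and the unknotting problem for 2-spheres in 4-manifolds}, arXiv:2611.00355.

\bibitem{HL} N.~Habegger and X.-S.~Lin, \emph{The classification of links up to link-homotopy}, J. Amer. Math. Soc. 3 (1990).

\bibitem{IIKM} V.~Ionin, S.~O.~Ivanov, A.~Kuzminskiy, and R.~Mikhailov, \emph{Pronilpotent completions of groups and concordance theory}, arXiv:2612.34007.

\bibitem{KLR} M.~Kegel, S.~Y.~Li, and Q.~Ren, \emph{Small undecidable groups and unrecognizable 4-manifolds}, arXiv:2609.10461.

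\bibitem{KT} D.~Koenig and A.~Tsvietkova, \emph{NP-hard problems naturally arising in knot theory}, Trans. Amer. Math. Soc. Ser. B 8 (2021).

\bibitem{Krushkal} V.~S.~Krushkal, \emph{Additivity properties of Milnor's $\bar\mu$-invariants}, J. Knot Theory Ramifications 7 (1998).

\bibitem{Manolescu} C.~Manolescu, \emph{From knots to four-manifolds}, arXiv:2601.05425.

\bibitem{Matiyasevich} Yu.~V.~Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{MRST} A.~de Mesmay, Y.~Rieck, E.~Sedgwick, and M.~Tancer, \emph{The unbearable hardness of unknotting}, Adv. Math. 381 (2021).

\bibitem{Milnor} J.~Milnor, \emph{Link groups}, Ann. of Math. 59 (1954).

\bibitem{Powell} M.~Powell, \emph{The four-genus of a link, Levine--Tristram signatures and satellites}, J. Knot Theory Ramifications 26 (2017).

\bibitem{PRT} M.~Powell, A.~Ray, and P.~Teichner, \emph{The 4-dimensional disc embedding theorem and dual spheres}, Selecta Math.

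\bibitem{Romankov} V.~A.~Roman'kov, \emph{Unsolvability of the endomorphic reducibility problem in free nilpotent groups and in free rings}, Algebra and Logic 16 (1977).

\bibitem{Stallings} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965).

\bibitem{Strebel} R.~Strebel, \emph{A homological approach to the derived series of a group}, Comment. Math. Helv. 49 (1974).

\end{thebibliography}

\end{document}
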